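\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\e}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sgn}{sgn}

\title{Metric characterizations of uniform smoothness\\ and of the UMD property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
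\maketitle

\begin{abstract}
We characterize, by an inequality between distances, the Banach spaces that
have an equivalent uniformly smooth norm of a given power type. This answers a
question of Mendel and Naor in the Ribe program. The inequality is Ball's
Markov type inequality with a transition operator that may change with time,
and it has no scaling parameter. One special case, an Enflo type inequality
along decision trees, already suffices. The same method gives an explicit
metric characterization of the UMD property. Both inequalities also hold in
trees, planar graphs and doubling metric spaces.

\smallskip
\noindent{\it Keywords:} Ribe program, martingale type, uniformly smooth
spaces, UMD spaces, Markov type, Rota dilation.

\noindent{\it MSC:} 46B85; 46B20, 60G46, 60J10.
\end{abstract}

\section{Introduction and preliminaries}

Let $\B$ be a real Banach space and $1<q\le2$. The space $\B$ has
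\emph{martingale type} $q$ if there is a constant $C$ such that
\begin{equation}\label{mtype}
 \E\Big\|\sum_{k=1}^n d_k\Big\|^q\le C^q\sum_{k=1}^n\E\|d_k\|^q
\end{equation}
for all finite sequences of $\B$-valued martingale differences. We write
$t_q(\B)$ for the least such $C$. Pisier \cite{Pi1} proved that \eqref{mtype}
holds iff $\B$ is \emph{$q$-smooth}, which means that $\B$ has an equivalent
norm with modulus of smoothness $O(t^q)$. He also proved that every
superreflexive space is $q$-smooth for some $q>1$. The dual notion, martingale
cotype, corresponds in the same way to uniform convexity of power type.

\medskip

These properties depend only on the finite dimensional subspaces of $\B$. By
Ribe's theorem \cite{Ri} they are therefore determined by the metric of $\B$.
The Ribe program asks for explicit inequalities between distances that express
them, and that can then be studied in arbitrary metric spaces; see \cite{Na}.
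It began with Bourgain's characterization of superreflexivity \cite{Bo2}.
Rademacher type was treated in \cite{BMW,MN2}, and was finally identified with
Enflo type in \cite{IVV}. Rademacher cotype was characterized in \cite{MN3}.
Martingale cotype is equivalent to Markov convexity, by \cite{LNP,MN4}. In the
last of these papers Mendel and Naor asked for a metric characterization of
$q$-smoothness.

The closest earlier work concerns Markov chains. Let $(\Omega,\mu)$ be a finite
probability space whose points all have positive mass. A \emph{symmetric Markov
operator} is a stochastic matrix $T$ on $\Omega$ with
$\mu(x)T(x,y)=\mu(y)T(y,x)$. The \emph{chain driven by} such operators
$T_1,\dots,T_n$ is the random sequence $(u_0,\dots,u_n)$ with law
$$
 \mu(x_0)\,T_1(x_0,x_1)\cdots T_n(x_{n-1},x_n).
$$
Each $u_k$ has law $\mu$, and $(u_n,\dots,u_0)$ is the chain driven by
$T_n,\dots,T_1$. For a metric space $(\M,d)$ and a map $f:\Omega\to\M$, consider
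the inequality
\begin{equation}\label{main}
 \E\,d\big(f(u_0),f(u_n)\big)^q\le
 C^q\sum_{k=1}^n\E\,d\big(f(u_{k-1}),f(u_k)\big)^q .
\end{equation}
The space $\M$ has \emph{Markov type} $q$ in the sense of Ball \cite{Ba} if
\eqref{main} holds, with one constant, whenever $T_1=\dots=T_n$. Naor, Peres,
Schramm and Sheffield \cite{NPSS} showed that $q$-smooth spaces have Markov type
$q$. In the other direction, it was proved recently in \cite{OA} that a Banach
space of Markov type $q>1$ is superreflexive. That theorem gives smoothness of
some power type, but does not identify the exponent.

\medskip

The purpose of this paper is to answer the question of Mendel and Naor for
every $q\in(1,2]$. Call $T$ a \emph{square} if $T=Q^2$ for a symmetric Markov
operator $Q$. Conditional expectations are squares, and so are the members of
any symmetric diffusion semigroup on $\Omega$. We say that $\M$ has
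\emph{inhomogeneous Markov type} $q$ if \eqref{main} holds, with one constant,
for all $\Omega$, $n$, $f$ and all squares $T_1,\dots,T_n$. The least constant
is denoted by $I_q(\M)$. Our first result, Theorem \ref{thm-main}, says that
\begin{center}
\emph{a Banach space is $q$-smooth iff it has inhomogeneous Markov type $q$.}
\end{center}

The reduction from squares to conditional expectations follows the work of Mart\'\i nez, Torrea and Xu \cite{MTX}, who
characterized martingale type and cotype by Littlewood-Paley-Stein inequalities
for semigroups. Following Stein \cite{St}, they used Rota's theorem \cite{Ro} to
replace the square of a symmetric Markov operator by a conditional expectation,
and then applied a martingale inequality. Their inequalities involve the linear
structure of $\B$. In section 2 we dilate several noncommuting squares at once.
The increment $f(u_n)-f(u_0)$ then becomes the sum of a forward and a backward
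martingale, as in \cite{LZ,NPSS}, and only distances remain in the final
estimate.

The main new point is the converse. The increments of a martingale depend on the
whole past, whereas the chain in \eqref{main} must stay in equilibrium. We
reconcile the two by placing a random sign at every vertex of a binary tree. The
signs select a branch, and the $k$th operator refreshes the $k$th sign on that
branch. This operator is a conditional expectation, and every Walsh-Paley
martingale can be read off from the resulting chain.

\medskip

In section 3 we single out two special cases of \eqref{main}, each of which is
still equivalent to $q$-smoothness (Theorem \ref{thm-tree}). One concerns
decision trees on the discrete cube. The other concerns random products of
involutions in finite groups. If the queries are not adaptive, or the group is
abelian, they characterize Rademacher type instead.

\medskip

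Section 4 deals with the UMD property, for which we know of no earlier explicit
metric characterization. We apply the forward and backward martingales to random
walks that are not symmetric. A drift term is left over, and for suitable walks
on $\Z^N$ it is a discrete Hilbert transform of the gradient of $f$. This yields,
for each $N$, one inequality on the grid $\{1,\dots,2N\}^N$, and these
inequalities characterize UMD spaces (Theorem \ref{thm-umd}).

\medskip

Section 5 shows that the two invariants are useful outside the linear setting.
Inhomogeneous Markov type implies both Markov type and Enflo type in every metric
space. Our inequalities hold in trees, planar graphs and doubling spaces. As an
application, martingale type passes through snowflake embeddings with the best
possible exponent (Corollary \ref{cor-snow}).

\medskip

We shall use the following known facts, where $\|X\|_p=(\E\|X\|^p)^{1/p}$. If
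$\B$ has martingale type $q$, then for every $p\in(1,\infty)$ all martingale
differences satisfy
\begin{equation}\label{mtype-p}
 \Big\|\sum_k d_k\Big\|_p\le C\,\Big\|\Big(\sum_k\|d_k\|^q\Big)^{1/q}\Big\|_p .
\end{equation}
Conversely, $\B$ has martingale type $q$ as soon as \eqref{mtype-p} holds for one
$p\in(1,\infty)$ and all \emph{Walsh-Paley} differences. These are the sequences
$d_k=\e_k\,b(\e_1,\dots,\e_{k-1})$, where the $\e_k$ are independent uniform
signs and $b$ is a $\B$-valued function on words. See \cite[Section 3]{Pi1} and
\cite[Chapter 10]{Pi2}. Next, for any filtration $(\F_k)$ and $1<p,q<\infty$,
Stein's inequality says that $(h_k)\mapsto(\E[h_k|\F_{k-1}])$ is bounded on
$L^p(\ell^q)$ by a constant depending only on $p$ and $q$; see
\cite[Section 2]{MTX}. Together with \eqref{mtype-p} it gives
\begin{equation}\label{adapted}
 \Big\|\sum_k\big(\Delta_k-\E[\Delta_k|\F_{k-1}]\big)\Big\|_p
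 \le C\,\Big\|\Big(\sum_k\|\Delta_k\|^q\Big)^{1/q}\Big\|_p
\end{equation}
for every adapted sequence $(\Delta_k)$ in a space of martingale type $q$. The
letter $C$ denotes constants that depend only on the target space and on the
exponents.

\section{Metric inequalities for products of symmetric Markov operators}

\begin{theorem}\label{thm-main}
Let $\B$ be a Banach space and $1<q\le2$. The conditions below are equivalent.
\begin{itemize}
\item[{\sf i)}] $\B$ has martingale type $q$, that is, $\B$ is $q$-smooth.
\item[{\sf ii)}] $\B$ has inhomogeneous Markov type $q$.
\item[{\sf iii)}] For every (equivalently, for some) $p\in(1,\infty)$ there is a
constant $C$ such that, for all chains driven by squares and all
$f:\Omega\to\B$,
$$
 \Big\|\max_{k\le n}\|f(u_k)-f(u_0)\|\Big\|_p\le
 C\,\Big\|\Big(\sum_{k=1}^n\|f(u_k)-f(u_{k-1})\|^q\Big)^{1/q}\Big\|_p .
$$
\item[{\sf iv)}] There is a constant $C$ such that, for all conditional
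expectations $E_1,\dots,E_n$ on a finite probability space $\Omega$ and all
$f:\Omega\to\B$,
$$
 \|f-E_1\cdots E_nf\|_q^q\le C^q\sum_{k=1}^n\|f-E_kf\|_q^q .
$$
\end{itemize}
Moreover $I_q(\B)\le2t_q(\B)$, and all Walsh-Paley differences satisfy
\eqref{mtype} with $C=2I_q(\B)$.
\end{theorem}

The proof needs three lemmas. The first is a simultaneous version of one step of
Rota's dilation. It shows that, for any metric space, it is enough to test
\eqref{main} on conditional expectations.

\begin{lemma}\label{dilation}
Let $Q_1,\dots,Q_n$ be symmetric Markov operators on $(\Omega,\mu)$. There are a
finite probability space $(\Omega',\mu')$, a map $\pi:\Omega'\to\Omega$ and
conditional expectations $E_1,\dots,E_n$ on $\Omega'$ with the following
property. If $(u'_k)$ is the chain driven by $E_1,\dots,E_n$, then
$(\pi(u'_k))$ is the chain driven by $Q_1^2,\dots,Q_n^2$.
\end{lemma}

\begin{proof}
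Let $\Omega'\subset\Omega^{n+1}$ be the support of the probability measure
$$
 \mu'(x,w_1,\dots,w_n)=\mu(x)\prod_{j=1}^nQ_j(x,w_j).
$$
Let $\pi$ be the first coordinate and $E_k$ the conditional expectation given
$w_k$. Since $Q_k$ is symmetric, the law of $x$ given $w_k$ is $Q_k(w_k,\cdot)$.
So the $k$th step of the chain keeps $w_k$, draws a new $x$ from
$Q_k(w_k,\cdot)$, and then draws each $w_j$ with $j\ne k$ independently from
$Q_j(x,\cdot)$. Write $u'_k=(x^k,w^k_1,\dots,w^k_n)$. It follows that
$$
 x^0,\ w_1^0,\ x^1,\ w_2^1,\ x^2,\ \dots,\ w_n^{n-1},\ x^n
$$
is the chain driven by $Q_1,Q_1,Q_2,Q_2,\dots,Q_n,Q_n$. Keeping every other term
gives the assertion.
\end{proof}

The second lemma is a variant of the Lyons-Zheng decomposition \cite{LZ}, whose
time-homogeneous form is the basis of \cite{NPSS}. For conditional expectations
it holds separately at each step. This is what allows the operator to change
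with time.

\begin{lemma}\label{decomposition}
Let $(u_k)$ be the chain driven by conditional expectations $E_1,\dots,E_n$, and
let $f:\Omega\to\B$. Put $\Delta_k=f(u_k)-f(u_{k-1})$,
$\F_k=\sigma(u_0,\dots,u_k)$, $\G_k=\sigma(u_k,\dots,u_n)$ and
$$
 A_k=\Delta_k-\E[\Delta_k|\F_{k-1}],\qquad B_k=\Delta_k-\E[\Delta_k|\G_k].
$$
Then $(A_1,\dots,A_n)$ and $(B_n,\dots,B_1)$ are sequences of martingale
differences, and
$$
 \Delta_k=A_k+B_k,\qquad \|A_k\|_q\le\|\Delta_k\|_q,\qquad
 \|B_k\|_q\le\|\Delta_k\|_q .
$$
\end{lemma}

\begin{proof}
The first assertion holds because $\Delta_k$ is measurable for both $\F_k$ and
$\G_{k-1}$. The points $u_{k-1}$ and $u_k$ lie in the same atom of the partition
that defines $E_k$. Hence $E_kf(u_{k-1})=E_kf(u_k)$, and we call this value
$m_k$. The Markov property, in the two directions of time, gives
$$
 \E[f(u_k)|\F_{k-1}]=m_k=\E[f(u_{k-1})|\G_k].
$$
Thus $A_k=f(u_k)-m_k$ and $B_k=m_k-f(u_{k-1})$, so that $A_k+B_k=\Delta_k$.
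Consequently $A_k=\E[\Delta_k|\G_k]$ and $B_k=\E[\Delta_k|\F_{k-1}]$, and the
norm estimates follow from Jensen's inequality.
\end{proof}

The third lemma goes from martingales to chains. Let $D_n$ be the set of words
of length less than $n$ in the letters $\pm1$. Equip
$\Omega_n=\{-1,1\}^{D_n}$ with the uniform measure. Each $x\in\Omega_n$ selects a
branch $v_1(x),\dots,v_n(x)$ of $D_n$: the word $v_1(x)$ is empty, and
$v_{k+1}(x)$ is the word $v_k(x)$ followed by the letter $x(v_k(x))$. Let
$\sigma_k(x)$ be obtained from $x$ by changing the sign at $v_k(x)$.

The word $v_k(x)$ has length $k-1$, and it depends only on the values of $x$ at
shorter words. Therefore $v_k(\sigma_k(x))=v_k(x)$, and $\sigma_k$ is an
involution of $\Omega_n$. It follows that
\begin{equation}\label{tree-exp}
 E_kf=\tfrac12\,(f+f\circ\sigma_k)
\end{equation}
is a conditional expectation. Given Walsh-Paley differences
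$d_k=\e_k\,b(\e_1,\dots,\e_{k-1})$, with $b:D_n\to\B$, define
\begin{equation}\label{tree-f}
 f(x)=\sum_{v\in D_n}x(v)\,b(v),\qquad x\in\Omega_n .
\end{equation}

\begin{lemma}\label{tree}
The chain driven by the operators \eqref{tree-exp} can be realized on the same
probability space as $\e_1,\dots,\e_n$ so that the function \eqref{tree-f}
satisfies
\begin{itemize}
\item[{\sf a)}] $\|f(u_k)-f(u_{k-1})\|\le2\|d_k\|$ and $(f-E_kf)(u_k)=d_k$ for
$1\le k\le n$;
\item[{\sf b)}] $\E\big[f(u_n)-f(u_0)\,\big|\,u_n\big]=d_1+\dots+d_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y$ be uniform in $\Omega_n$ and independent of the $\e_k$, and let $z_k$ be
the word $(\e_1,\dots,\e_{k-1})$. Put $u_0=y$. Let $u_k$ be obtained from $y$ by
replacing its values at $z_1,\dots,z_k$ with $\e_1,\dots,\e_k$. By induction on
$j$ we have $v_j(u_{k-1})=z_j$ for $j\le k$. So $u_k$ arises from $u_{k-1}$ by
writing a fresh uniform sign at $v_k(u_{k-1})$, which is the transition rule of
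$E_k$.

Now
$$
 f(u_k)-f(u_{k-1})=\big(\e_k-y(z_k)\big)\,b(z_k),\qquad
 (f-E_kf)(x)=x(v_k(x))\,b(v_k(x)).
$$
Since $v_k(u_k)=z_k$ and $u_k(z_k)=\e_k$, this proves {\sf a)}. Knowing $u_n$ is
the same as knowing $\e_1,\dots,\e_n$ and the values of $y$ outside
$\{z_1,\dots,z_n\}$. Given these data, each $y(z_k)$ is still a uniform sign.
Summing the first identity over $k$ and conditioning on $u_n$ gives {\sf b)}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
{\sf i)} $\Rightarrow$ {\sf ii)} and {\sf iii)}. By Lemma \ref{dilation} we may
assume that the chain is driven by conditional expectations. Lemma
\ref{decomposition} and \eqref{mtype} give
$$
 \|f(u_n)-f(u_0)\|_q\le\Big\|\sum_kA_k\Big\|_q+\Big\|\sum_kB_k\Big\|_q
 \le2t_q(\B)\Big(\sum_k\|\Delta_k\|_q^q\Big)^{1/q}.
$$
Thus $I_q(\B)\le2t_q(\B)$. Furthermore,
$$
 \max_k\|f(u_k)-f(u_0)\|\le
 \max_k\Big\|\sum_{j\le k}A_j\Big\|+2\max_k\Big\|\sum_{j\ge k}B_j\Big\| .
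$$
Apply Doob's inequality and then \eqref{adapted} to each term, using the
filtration $\G_n\subset\dots\subset\G_0$ for the second one. This gives
{\sf iii)} for every $p$.

{\sf ii)} or {\sf iii)} $\Rightarrow$ {\sf i)}. Suppose that {\sf iii)} holds for
some $p$. For Walsh-Paley differences, Lemma \ref{tree} and Jensen's inequality
give
$$
 \Big\|\sum_kd_k\Big\|_p\le\|f(u_n)-f(u_0)\|_p\le
 2C\,\Big\|\Big(\sum_k\|d_k\|^q\Big)^{1/q}\Big\|_p .
$$
Under {\sf ii)} the same holds with $p=q$ and $C=I_q(\B)$. In both cases $\B$ has
martingale type $q$, by the criterion stated after \eqref{mtype-p}.

{\sf ii)} $\Rightarrow$ {\sf iv)}. For the chain driven by $E_1,\dots,E_n$ we
have
$$
 (f-E_1\cdots E_nf)(u_0)=\E[f(u_0)-f(u_n)\,|\,u_0].
$$
Also $\|f(u_k)-f(u_{k-1})\|_q\le2\|f-E_kf\|_q$, because
$E_kf(u_{k-1})=E_kf(u_k)$. So {\sf iv)} holds with $C=2I_q(\B)$.

{\sf iv)} $\Rightarrow$ {\sf i)}. In the setting of Lemma \ref{tree} we have
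$\|f-E_kf\|_q=\|d_k\|_q$. Reversing the chain shows that
$\E[f(u_0)|u_n]=(E_n\cdots E_1f)(u_n)$, so that
$\|f-E_n\cdots E_1f\|_q=\|\sum_kd_k\|_q$. Hence {\sf iv)}, applied to
$E_n,\dots,E_1$, is \eqref{mtype} for Walsh-Paley differences.
\end{proof}

\begin{remark}
Squares cannot be replaced by arbitrary symmetric Markov operators in the
definition of $I_q$. On $\Z/2n\Z$, let $T_k$ exchange $2j$ with $2j+1$ for odd
$k$, and $2j+1$ with $2j+2$ for even $k$. Then $u_n=u_0+n$. For
$f(x)=e^{i\pi x/n}$ the left side of \eqref{main} equals $2^q$, while the sum on
the right is at most $n(\pi/n)^q$.
\end{remark}

\begin{remark}
For Hilbert space and $q=2$, condition {\sf iv)} is a form of the noncommutative
union bound of quantum information theory; see \cite{Ga}. The sequence
$y(z_k)b(z_k)$ in Lemma \ref{tree} is the decoupled tangent sequence of $(d_k)$
in the sense of \cite{KW}.
\end{remark}

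\begin{remark}
Lemma \ref{tree} uses the order in which the $E_k$ are applied. So Theorem
\ref{thm-main} says nothing about spaces that are only assumed to have Markov type
in Ball's sense. In particular it does not contain the theorem of \cite{OA}.
\end{remark}

\section{Decision trees and finite groups}

A \emph{decision tree} on $\{-1,1\}^N$ queries distinct coordinates of a point
$x$, one after another. The answers obtained so far determine whether it stops
and, if not, which coordinate it queries next. Let $J(x)$ be the set of queried
coordinates. Below, $x$ is uniform in the cube, $x^{(i)}$ is $x$ with the $i$th
sign changed, and $x'$ is obtained from $x$ by replacing the coordinates in
$J(x)$ with fresh independent uniform signs.

\begin{theorem}\label{thm-tree}
Let $\B$ be a Banach space with metric $d$, and let $1<q\le2$. The conditions
below are equivalent.
\begin{itemize}
\item[{\sf i)}] $\B$ is $q$-smooth.
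\item[{\sf ii)}] There is a constant $C$ such that, for every finite group $G$,
all $s_1,\dots,s_n\in G$ with $s_k^2=1$ and every $f:G\to\B$,
\begin{equation}\label{group}
 \E\,d\big(f(g),f(g\,s_1^{\alpha_1}\cdots s_n^{\alpha_n})\big)^q
 \le C^q\sum_{k=1}^n\E\,d\big(f(g),f(gs_k)\big)^q .
\end{equation}
Here $g\in G$ and $\alpha\in\{0,1\}^n$ are independent and uniform.
\item[{\sf iii)}] There is a constant $C$ such that, for every $N$, every
decision tree on $\{-1,1\}^N$ and every $f:\{-1,1\}^N\to\B$,
\begin{equation}\label{adaptive}
 \E\,d\big(f(x),f(x')\big)^q\le
 C^q\,\E\sum_{i\in J(x)}d\big(f(x),f(x^{(i)})\big)^q .
\end{equation}
\end{itemize}
In an arbitrary metric space, inhomogeneous Markov type $q$ implies {\sf ii)},
and {\sf ii)} implies {\sf iii)}.
\end{theorem}

\begin{proof}
On $G$, the operator $E_kf(g)=\frac12(f(g)+f(gs_k))$ is a conditional
expectation. The chain driven by these operators is
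$u_k=g\,s_1^{\alpha_1}\cdots s_k^{\alpha_k}$. So \eqref{main} implies
\eqref{group}, and {\sf i)} $\Rightarrow$ {\sf ii)} follows from Theorem
\ref{thm-main}.

{\sf ii)} $\Rightarrow$ {\sf iii)}. Let $\sigma_k$ change the sign of the $k$th
queried coordinate, and fix the points on which fewer than $k$ queries are made.
It does not affect the first $k-1$ answers, so it is an involution. Let $G$ be
the group of all permutations of the cube, acting on the right. Fix a point
$x_0$, so that $x=x_0g$ is uniform. Apply \eqref{group} to $g\mapsto f(x_0g)$ and
to the involutions $\sigma_N,\dots,\sigma_1$, in this order.

The sum on the right of \eqref{group} becomes the one in \eqref{adaptive}. To
identify the left side, follow the point $x$. The involutions $\sigma_k$ with
$k>|J(x)|$ come first and fix it. When the turn of $\sigma_k$ comes, for
$k\le|J(x)|$, only coordinates queried after the $k$th one have been changed. So
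$\sigma_k$ acts on the $k$th coordinate queried at $x$. Each coordinate in $J(x)$
is thus changed independently with probability $\frac12$, and the final point is
$x'$.

{\sf iii)} $\Rightarrow$ {\sf i)}. On $\Omega_n$ take the decision tree that
queries $v_1(x),\dots,v_n(x)$, and the function \eqref{tree-f}. The answers
$\e_k=x(v_k(x))$ are independent uniform signs, and
$\E[f(x)-f(x')\,|\,x]=\sum_kd_k$. The right side of \eqref{adaptive} equals
$(2C)^q\sum_k\E\|d_k\|^q$. Jensen's inequality gives \eqref{mtype} for
Walsh-Paley differences.
\end{proof}

\begin{remark}
If $J(x)=\{1,\dots,N\}$, then $x'$ is independent of $x$ and \eqref{adaptive} is
the Poincar\'e inequality on the cube. For Banach spaces this is equivalent to
Rademacher type $q$, by \cite{IVV}. Inequality \eqref{group} for abelian groups
reduces to the same inequality. Since there are nonreflexive spaces of type 2
\cite{Ja}, adaptivity and noncommutativity are essential in Theorem
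\ref{thm-tree}. The device of resampling queried coordinates one at a time goes
back to the influence inequality of \cite{OSSS}. There the exponent is 1 and the
coordinates are resampled in the opposite order.
\end{remark}

\noindent{\bf Problem 1.} {\em Which Banach spaces satisfy \eqref{group} for all
finite nilpotent groups of a fixed step at least 2?}

\section{The UMD property}

A Banach space is UMD if its martingale differences are unconditional in $L^p$
for some, or every, $p\in(1,\infty)$. Let $h_p(\B;N)$ be the norm on
$\ell^p_N(\B)$ of the Hilbert matrix
$$
 (Hb)_i=\sum_{j\ne i}\frac{b_j}{i-j},\qquad 1\le i\le N .
$$
For each $p\in(1,\infty)$, the space $\B$ is UMD iff $\sup_Nh_p(\B;N)<\infty$.
This is the discrete form \cite{BGM} of the theorems of Burkholder \cite{Bu} and
Bourgain \cite{Bo1}. We also use that UMD spaces are superreflexive (see
\cite{Pi2}), so that they have martingale type $q$ for all $q$ close enough to 1.

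Fix $N\ge2$ and $m\ge1$. Put $L_N=2\sum_{r=1}^N1/r$, which is comparable to
$\log N$, and let $e_1,\dots,e_N$ be the standard basis of $\Z^N$. For
$1\le i\le N$, let $\nu_i$ be the probability measure on $\Z^N$ with
$$
 \nu_i\big(\sgn(i-j)\,e_j\big)=\frac1{L_N\,|i-j|}\qquad(j\ne i),
$$
the remaining mass being at the origin. Let $\Lambda=\{1,\dots,2m\}^N$. For a
metric space $\M$, let $U_p(\M;N,m)$ be the least $U$ such that every
$f:\Lambda\to\M$ satisfies
\begin{equation}\label{umd}
 \sum_{i=1}^N\sum_{x,y\in\Lambda}\nu_i^{*m}(y-x)\,d\big(f(x),f(y)\big)^p
 \le U^p\sum_{j=1}^N\ \sum_{x,\,x+e_j\in\Lambda}d\big(f(x),f(x+e_j)\big)^p .
\end{equation}
The triangle inequality gives $U_p(\M;N,m)\le m$ for every $\M$. UMD spaces are
exactly the Banach spaces in which a factor $\log N$ is gained.

\begin{theorem}\label{thm-umd}
For a Banach space $\B$ the conditions below are equivalent.
\begin{itemize}
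\item[{\sf i)}] $\B$ is UMD.
\item[{\sf ii)}] For every (equivalently, for some) $p\in(1,\infty)$ there is a
constant $C$ such that
$$U_p(\B;N,N)\le C\,\frac N{\log N},\qquad N\ge2 .$$
\item[{\sf iii)}] There are $q\in(1,2]$ and a constant $C$ such that
$$U_q(\B;N,m)\le C\Big(m^{1/q}+\frac m{\log N}\Big),\qquad N\ge2,\ m\ge1 .$$
\end{itemize}
If $\B$ is UMD, then {\sf iii)} holds for every $q$ such that $\B$ has martingale
type $q$.
\end{theorem}

The main estimate concerns fields that need not be gradients. A \emph{field} is
a finitely supported function $w:\Z^N\times\Z^N\to\B$ with $w(y,x)=-w(x,y)$. Only
its values on edges will matter, and we put
$$
 \|w\|_p^p=\sum_{j=1}^N\sum_{x\in\Z^N}\|w(x,x+e_j)\|^p .
$$
Given $i$ and $x\in\Z^N$, let $Z_k=x+\xi_1+\dots+\xi_k$, where the $\xi_k$ are
independent with law $\nu_i$. For a function $X$ of $i$, $x$ and the $\xi_k$,
write
$$
 \tn X_p^p=\sum_{i=1}^N\sum_{x\in\Z^N}\E\|X\|^p .
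$$
The proof below uses the nonsymmetric form of the forward-backward
decomposition, which is familiar from interacting particle systems \cite{SVY}.

\begin{lemma}\label{field}
Let $\B$ have martingale type $q$ and let $q\le p<\infty$. Every field $w$
satisfies
$$
 \tn{\textstyle\sum_{k=1}^m w(Z_{k-1},Z_k)}_p\le
 \Big(\frac{m}{L_N}\,h_p(\B;N)+C\,m^{1/q}\Big)\|w\|_p .
$$
\end{lemma}

\begin{proof}
Put $\Delta_k=w(Z_{k-1},Z_k)$ and
$$
 D_i^+(z)=\E\,w(z,z+\xi_1),\qquad D_i^-(z)=\E\,w(z-\xi_1,z),
$$
$$
 A_k=\Delta_k-D_i^+(Z_{k-1}),\qquad B_k=\Delta_k-D_i^-(Z_k).
$$
Adding the two resulting expressions for $\Delta_k$, and summing over $k$, we get
\begin{equation}\label{nonsym}
 2\sum_{k=1}^m\Delta_k=\sum_{k=1}^mA_k+\sum_{k=1}^mB_k+D_i^+(Z_0)+D_i^-(Z_m)
 +\sum_{k=1}^{m-1}(D_i^++D_i^-)(Z_k).
\end{equation}

Counting measure is invariant under translations. So in the definition of
$\tn\cdot_p$ we may sum over the position of any one $Z_k$ instead of $Z_0=x$,
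without changing the law of the $\xi$'s. Since $\sum_{i\ne j}|i-j|^{-1}\le L_N$
for each $j$, it follows that
$$
 \tn{\Delta_k}_p^p=\sum_{j=1}^N\sum_{i\ne j}\frac1{L_N|i-j|}
 \sum_{z\in\Z^N}\|w(z,z+e_j)\|^p\le\|w\|_p^p .
$$
By Jensen's inequality, $D_i^+(Z_{k-1})$ and $D_i^-(Z_k)$ also have norm at most
$\|w\|_p$. Hence $A_k$ and $B_k$ have norm at most $2\|w\|_p$.

For fixed $i$ and $Z_0$, the $A_k$ are martingale differences. By \eqref{mtype-p}
and Minkowski's inequality, which applies because $p\ge q$,
$$
 \tn{\textstyle\sum_kA_k}_p\le C\Big(\sum_k\tn{A_k}_p^q\Big)^{1/q}
 \le2C\,m^{1/q}\|w\|_p .
$$
For fixed $i$ and $Z_m$ we have $Z_k=Z_m-\xi_m-\dots-\xi_{k+1}$ and
$\Delta_k=w(Z_k-\xi_k,Z_k)$. So $B_m,\dots,B_1$ are martingale differences, and
the same bound holds for $\sum_kB_k$.

It remains to estimate the last sum in \eqref{nonsym}. Let
$c_j(z)=w(z,z+e_j)+w(z-e_j,z)$. By antisymmetry, this expression changes sign
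when $e_j$ is replaced by $-e_j$. Therefore
$$
 (D_i^++D_i^-)(z)=\sum_{j\ne i}\frac{\sgn(i-j)}{L_N|i-j|}\,c_j(z)
 =\frac1{L_N}\big(Hc(z)\big)_i .
$$
Summing over $i$ first, for each fixed position $z$ of $Z_k$, we obtain
$$
 \tn{(D_i^++D_i^-)(Z_k)}_p\le\frac{h_p(\B;N)}{L_N}
 \Big(\sum_{z}\sum_j\|c_j(z)\|^p\Big)^{1/p}
 \le\frac{2h_p(\B;N)}{L_N}\,\|w\|_p .
$$
Inserting these estimates in \eqref{nonsym} proves the lemma.
\end{proof}

\begin{proposition}\label{two-sided}
For every Banach space $\B$ and $1<p<\infty$,
\begin{equation}\label{lower}
 U_p(\B;N,m)\ge\frac m{2L_N}\,h_p(\B;N).
\end{equation}
If $\B$ has martingale type $q\le p$, then
\begin{equation}\label{upper}
 U_p(\B;N,m)\le\frac m{L_N}\,h_p(\B;N)+C\,m^{1/q}.
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{lower}, take $f(x)=\sum_jx_jb_j$ with $b_j\in\B$. If $z$ lies in the
support of $\nu_i^{*m}$, then $\sum_j|z_j|\le m$. The number of $x\in\Lambda$ with
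$x+z\in\Lambda$ is therefore
$$
 |\Lambda|\prod_j\Big(1-\frac{|z_j|}{2m}\Big)\ge\frac{|\Lambda|}2 .
$$
The mean of $\sum_jz_jb_j$ under $\nu_i^{*m}$ is $(m/L_N)(Hb)_i$. By Jensen's
inequality the left side of \eqref{umd} is at least
$\frac12|\Lambda|(m/L_N)^p\sum_i\|(Hb)_i\|^p$. The sum on the right is at most
$|\Lambda|\sum_j\|b_j\|^p$, and \eqref{lower} follows.

For \eqref{upper}, let $f:\Lambda\to\B$. Define the \emph{gradient field} of $f$
by $w(x,y)=f(y)-f(x)$ if $x,y\in\Lambda$, and $w(x,y)=0$ otherwise. Each
coordinate of the walk $(Z_k)$ is monotone in $k$. So if $Z_0$ and $Z_m$ lie in
$\Lambda$, then so does the whole path, and
$\sum_kw(Z_{k-1},Z_k)=f(Z_m)-f(Z_0)$. The left side of \eqref{umd} is thus at
most $\tn{\sum_kw(Z_{k-1},Z_k)}_p^p$, while the sum on the right equals
$\|w\|_p^p$. Now apply Lemma \ref{field}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-umd}]
Let $\B$ be UMD with martingale type $q$. Then \eqref{upper} with $p=q$ gives
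{\sf iii)}. Given $p$, we may take $q\le p$. Since $N^{1/q}\le CN/\log N$,
estimate \eqref{upper} with $m=N$ gives {\sf ii)}. For the same reason {\sf iii)}
implies {\sf ii)} with $p=q$. Finally, if {\sf ii)} holds for some $p$, then
\eqref{lower} shows that $\sup_Nh_p(\B;N)<\infty$, so $\B$ is UMD.
\end{proof}

\begin{remark}
For $\B=\ell^q$ the estimate in {\sf iii)} is sharp, up to a constant, for all $m$
and $N$. The second term is needed by \eqref{lower}. For the first, take
$f(x)=x$. The steps of the walk never cancel, so the mean of $\|z\|_1$ under
$\nu_i^{*m}$ is $m(1-\nu_i(0))$. Moreover
$$
 \sum_{i=1}^N\big(1-\nu_i(0)\big)=\frac{N(L_N-2)}{L_N}\ge\frac N3 .
$$
Since $\|z\|_q^q\ge\|z\|_1$ on $\Z^N$, the count made in the proof of
\eqref{lower} gives $U_q(\ell^q;N,m)^q\ge m/6$.
\end{remark}

\section{Nonlinear spaces}

We first compare inhomogeneous Markov type with the two classical notions. For a
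Markov operator $T$ and a map $f:\Omega\to\M$, write
$$
 \En(T,f)=\sum_{x,y}\mu(x)\,T(x,y)\,d\big(f(x),f(y)\big)^q .
$$
Then \eqref{main} reads $\En(T_1\cdots T_n,f)\le C^q\sum_k\En(T_k,f)$. For
symmetric $Q$ the triangle inequality gives $\En(Q^2,f)\le2^q\En(Q,f)$. Recall
that $\M$ has \emph{Enflo type} $q$ if
$\E\,d(f(x),f(-x))^q\le C^q\sum_i\E\,d(f(x),f(x^{(i)}))^q$ for all maps $f$ from a
discrete cube to $\M$.

\begin{proposition}
A metric space of inhomogeneous Markov type $q$ has Markov type $q$ and Enflo
type $q$.
\end{proposition}

\begin{proof}
We have $\En(Q^{2n},f)\le(2I_q(\M))^q\,n\,\En(Q,f)$, and odd powers follow by the
triangle inequality. For Enflo type, use \eqref{adaptive} with all coordinates
queried. Then $x'$ is independent of $x$, so that
$\E\,d(f(x),f(-x))^q\le2^q\,\E\,d(f(x),f(x'))^q$.
\end{proof}

Following \cite{DLP}, we say that $\M$ \emph{threshold-embeds} into $\B$ if there
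are a constant $K$ and 1-Lipschitz maps $\varphi_\tau:\M\to\B$, $\tau>0$, such
that $\|\varphi_\tau(a)-\varphi_\tau(b)\|\ge\tau$ whenever $d(a,b)\ge K\tau$.
Doubling spaces and weighted planar graphs, in particular trees, threshold-embed
into Hilbert space; see \cite{DLP}. Ding, Lee and Peres proved there that a space
which threshold-embeds into a $q$-smooth space has Markov type $q$. Their idea is
that the martingales attached to all the $\varphi_\tau$ are dominated by a single
sequence. It applies to both of our invariants.

\begin{theorem}\label{threshold}
Suppose that $\M$ threshold-embeds into $\B$.
\begin{itemize}
\item[{\sf a)}] If $\B$ has martingale type $q$, then $\M$ has inhomogeneous
Markov type $q$.
\item[{\sf b)}] If $\B$ is UMD and $1<p<\infty$, then
$U_p(\M;N,N)\le CN/\log N$ for all $N\ge2$.
\end{itemize}
\end{theorem}

\begin{proof}
For $r<p<s$ put $\psi(t)=\min\{t^r,t^s\}$. For every $a\ge0$,
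\begin{equation}\label{integral}
 \int_0^\infty\tau^{p-1}\,\psi(a/\tau)\,d\tau=
 \Big(\frac1{p-r}+\frac1{s-p}\Big)a^p .
\end{equation}

{\sf a)} Take $p=q$ and $1<r<q<s$. By Lemma \ref{dilation} we may assume that the
chain is driven by conditional expectations. Put
$\alpha_k=d(f(u_{k-1}),f(u_k))$ and $S=(\sum_k\alpha_k^q)^{1/q}$. Fix $\tau>0$ and
apply Lemma \ref{decomposition} to $\varphi_\tau\circ f$, so that
$\|\Delta_k\|\le\alpha_k$. If $d(f(u_0),f(u_n))\ge K\tau$, then one of
$\sum_kA_k$ and $\sum_kB_k$ has norm at least $\tau/2$.

Let $\Delta'_k=\Delta_k$ on the event $\alpha_1^q+\dots+\alpha_k^q\le\tau^q$, and
$\Delta'_k=0$ elsewhere. Put $\Delta''_k=\Delta_k-\Delta'_k$. Both sequences are
adapted to $(\F_k)$, and
$$
 \Big(\sum_k\|\Delta'_k\|^q\Big)^{1/q}\le\min\{S,\tau\},\qquad
 \Big(\sum_k\|\Delta''_k\|^q\Big)^{1/q}\le S\,1_{\{S>\tau\}} .
$$
Apply \eqref{adapted} to the first sequence with exponent $s$, and to the second
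with exponent $r$. Chebyshev's inequality gives
$$
 \Prob\Big\{\Big\|\sum_kA_k\Big\|\ge\frac\tau2\Big\}\le
 \frac C{\tau^s}\,\E\min\{S,\tau\}^s+\frac C{\tau^r}\,\E\big[S^r1_{\{S>\tau\}}\big]
 \le2C\,\E\,\psi(S/\tau).
$$
Reversing time gives the same bound for $\sum_kB_k$. Thus
$$
 \Prob\big\{d(f(u_0),f(u_n))\ge K\tau\big\}\le4C\,\E\,\psi(S/\tau).
$$
Integrate against $\tau^{q-1}d\tau$ and use \eqref{integral} to obtain
\eqref{main}.

{\sf b)} Choose $1<r<p<s$ with $r\le2$ such that $\B$ has martingale type $r$. Let
$m=N$ and $R=N/\log N$. The constant in Lemma \ref{field} is then at most $CR$ for
both exponents $r$ and $s$. For an edge $e=\{x,y\}$ of $\Lambda$, put
$\alpha(e)=d(f(x),f(y))$. Fix $\tau$ and split the gradient field of
$\varphi_\tau\circ f$ into two fields, according to whether $R\alpha(e)\le\tau$ or
not. Apply Lemma \ref{field} to the first with exponent $s$ and to the second with
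exponent $r$. By Chebyshev's inequality,
$$
 \sum_{i=1}^N\sum_{x,y\in\Lambda}\nu_i^{*m}(y-x)\,
 1_{\{d(f(x),f(y))\ge K\tau\}}\le C\sum_e\psi\big(R\alpha(e)/\tau\big).
$$
Integration against $\tau^{p-1}d\tau$ gives \eqref{umd} with $U\le CR$.
\end{proof}

Let $W_q(\M)$ be the space of finitely supported probability measures on $\M$,
with the $q$-Wasserstein distance. Its Markov type was studied in \cite{ANN,Zo},
and the lifting argument below is taken from \cite{Zo}.

\begin{proposition}
For every metric space $\M$ we have $I_q(W_q(\M))\le2I_q(\M)$.
\end{proposition}

\begin{proof}
Let $E_1,\dots,E_n$ be conditional expectations on $\Omega$, which is enough by
Lemma \ref{dilation}. By approximation we may assume that each $f(x)$ is the
empirical measure of a point $F(x)\in\M^N$, with one $N$ for all $x$. Give $\M^N$
the metric $\rho(a,b)=(N^{-1}\sum_ld(a_l,b_l)^q)^{1/q}$. Summing over coordinates
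shows that $I_q(\M^N)\le I_q(\M)$.

The symmetric group $G$ on $N$ letters acts isometrically on $\M^N$, and the
Wasserstein distance from $f(x)$ to $f(y)$ is $\min_{g\in G}\rho(F(x),gF(y))$.
Choose minimizers $c(x,y)$ with $c(x,x)=1$ and $c(y,x)=c(x,y)^{-1}$. On
$\Omega\times G$, with the product of $\mu$ and the uniform measure, let $Q_k$ move
$(x,g)$ to $(y,g\,c(x,y))$ with probability $E_k(x,y)$. Put $F'(x,g)=gF(x)$. Then
$Q_k$ is symmetric and $\En(Q_k,F')=\En(E_k,f)$. Under $Q_k^2$ the first coordinate
moves according to $E_k^2=E_k$. Hence
$$
 \En(E_1\cdots E_n,f)\le\En(Q_1^2\cdots Q_n^2,F')
 \le I_q(\M)^q\sum_k\En(Q_k^2,F')\le\big(2I_q(\M)\big)^q\sum_k\En(E_k,f),
$$
as required.
\end{proof}

Inequality \eqref{main} has the same form for $(\M,d)$ and for its snowflake
$(\M,d^\theta)$, with only the exponent changed. This has the following
consequence for Banach spaces.

\begin{corollary}\label{cor-snow}
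Let $\X$ and $\B$ be Banach spaces, where $\B$ has martingale type $q$, and let
$1/q<\theta\le1$. Suppose that a map $\varphi:\X\to\B$ satisfies
$$
 \|a-b\|^\theta\le\|\varphi(a)-\varphi(b)\|\le K\|a-b\|^\theta,\qquad a,b\in\X .
$$
Then $\X$ has martingale type $\theta q$. If $\B$ is also UMD, then
$$
 h_{\theta q}(\X;N)=O\Big((\log N)^{\frac{1-\theta}{\theta(q-1)}}\Big).
$$
\end{corollary}

\begin{proof}
Composing with $\varphi$ gives $I_{\theta q}(\X)^\theta\le KI_q(\B)$. The first
assertion follows from Theorem \ref{thm-main}, applied to $\B$ and then to $\X$. In
the same way $U_{\theta q}(\X;N,m)^\theta\le K\,U_q(\B;N,m)$. Put
$R=L_N^{1/(q-1)}$ and $m=\lceil R^q\rceil$. Both $m^{1/q}$ and $m/L_N$ are
comparable to $R$, so $U_q(\B;N,m)\le CR$ by Theorem \ref{thm-umd}. Then
\eqref{lower} gives $h_{\theta q}(\X;N)=O(R^{1/\theta-1})$.
\end{proof}

The exponent $\theta q$ cannot be improved. Indeed, the $\theta$-snowflake of
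$L^{\theta q}$ embeds isometrically into $L^q$ \cite{MN1}, and $L^{\theta q}$ has
no type larger than $\theta q$.

Ohta \cite{Oh} proved that Alexandrov spaces of nonnegative curvature have Markov
type 2. His argument uses that the chain is the same forwards and backwards in
time, which leads to a last question.

\medskip
\noindent{\bf Problem 2.} {\em Does every Alexandrov space of nonnegative
curvature have inhomogeneous Markov type 2?}

\end{document}
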